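\documentclass[11pt]{article}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\rd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title{Infinite time horizon singular control problems with pure jump noise: smooth fit, free boundary and stochastic verification theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study an infinite time horizon singular control problem in $\R^n$, $n\ge2$, with a convex recursive cost. The noise is a pure jump L\'evy process whose small jumps are those of the isotropic $2s$-stable process, $0<s<1$. The HJB equation is therefore a fractional equation with a gradient constraint. We prove that the principle of smooth fit holds and find its exact order: the value function is locally of class $C^{2+s}$, and is no better near any point of the free boundary. The whole free boundary is a $C^{1,\alpha}$ hypersurface. A verification theorem then identifies the unique optimal control with the oblique reflection at this hypersurface. The starting point is a three-point estimate that uses dissipativity in place of ellipticity.
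\end{abstract}

\section{Introduction}

In a singular control problem the state may be displaced instantaneously, at a cost proportional to the displacement. Since the work of Bene\v s, Shepp and Witsenhausen \cite{BSW}, such problems have been approached through the \emph{principle of smooth fit}. It predicts that the value function is $C^2$ across the boundary of the waiting region. One then expects the optimal control to reflect the state at this boundary. For diffusions, the HJB equation with gradient constraint was studied by Evans \cite{Ev}. Soner and Shreve \cite{SS} proved smooth fit, regularity of the free boundary and optimality of reflection for planar Brownian motion with a convex cost. For higher dimensions we refer to \cite{Kr,Hy,CQ}, and to Dianetti and Ferrari \cite{DF}, who explain how the unknown regularity of the free boundary obstructs the characterization of optimal controls.

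Much less is known when the noise has jumps. In one dimension, barrier strategies are optimal for large classes of L\'evy processes \cite{BY,NY,MMO}. Optimal stopping shows that smooth fit then depends on the small time behaviour of the process and can fail \cite{AK}. In several dimensions, Moreno-Franco \cite{MF} and Kelbert and Moreno-Franco \cite{KM} obtain $W^{2,p}_{\rm loc}$ solutions in the presence of a nondegenerate Brownian part. For purely nonlocal Dirichlet problems with gradient constraints, Safdari \cite{Sa} obtains $C^{1,\alpha}$ solutions. To our knowledge, second order smooth fit and the regularity of the free boundary have remained open for pure jump noise in every dimension $n\ge2$.

We settle these questions for noise of isotropic stable type. The model equation, for $1/2<s<1$, is
\[
\max\{\rho V+(-\Delta)^sV-h,\ |DV|-1\}=0\quad\text{in }\R^n .
\]
All $s\in(0,1)$ are covered once the large jumps are modified to have a finite mean. We show that $V\in C^{2+s}_{\rm loc}(\R^n)$, that this exponent is sharp at every free boundary point, and that the free boundary is $C^{1,\alpha}$ with no singular points.

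Our starting idea comes from Luo, Li and Wei \cite{LLW}, who treat infinite horizon recursive problems with jumps and compact-valued controls. They compare three initial states under one control, and dissipativity closes the resulting estimate on the infinite horizon. This gives a one-sided bound for second derivatives without any ellipticity, on which they base a verification theorem. For linearly discounted costs such bounds are classical; see \cite{SS,Hy}. We apply this argument to singular controls, uniformly in a truncation of the small jumps. We then sharpen the lower bound to $D^2V\ge c\varphi I$, where $\varphi$ is the mean exit time of the stable process from the waiting region.

The main difficulty comes next. As in \cite{SS}, the slack $w$ in the gradient constraint solves an obstacle problem, but the obstacle depends on $V$. The theory of the fractional obstacle problem gives $w\in C^{1+\beta}$ for $\beta<s$. It does not control the other second derivatives of $V$, and it does not exclude cusps. We bound $|Dw|$ by a power of $\varphi$, and combine this with $D^2V\ge c\varphi I$. The result is a differential inequality along the direction of control on each side of the free boundary. These two inequalities improve the H\"older exponent of $D^2V$, and hence that of the obstacle. Iteration leads to $|Dw|\le C\varphi$, which forces the free boundary to be Lipschitz. The passage from Lipschitz to $C^{1,\alpha}$ is the boundary Harnack argument familiar from \cite{CSS,CRS}. The iteration is specific to jump noise, since its gain vanishes at $s=1$.

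Section 2 formulates the problem, states the main theorem and lists the known results that we use. Section 3 constructs a solution of the HJB equation with second order bounds. Section 4 proves smooth fit and the regularity of the free boundary. Section 5 contains the verification theorem and the construction of the optimal control.

\section{Singular recursive control problem with jumps}

Fix $n\ge2$ and $s\in(0,1)$. Put $L:=-(-\Delta)^s$, and let $\pi_s(\rd y)=c_{n,s}|y|^{-n-2s}\rd y$ be its L\'evy measure. The data $\pi,H,h,G$ satisfy the following conditions.

\smallskip
\textbf{(C1)} $\pi=\pi_s+m\ge0$, where $m$ is a finite signed measure, and $\int_{|y|>1}|y|\,\pi(\rd y)<\infty$.

\textbf{(C2)} $H\in C^\infty(\R^n)$, $D^2H>0$, $H(0)<0$, and $K:=\{H\le0\}$ is compact.

\textbf{(C3)} $h\in C^2(\R^n)$, $h\ge0$, $D^2h>0$, and $h(x)/|x|\to\infty$ as $|x|\to\infty$.

\textbf{(C4)} $G\in C^2(\R)$ is convex, $G(0)=0$, $G''$ is bounded, and $-\lambda\le G'\le-\rho$ for some $\lambda\ge\rho>0$.
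\smallskip

Condition (C1) includes the isotropic stable processes with $s>1/2$. For every $s$ it includes the truncated and the relativistic stable processes, and so the isotropic normal inverse Gaussian process. The inequality $G'\le-\rho$ is the dissipativity of the driver.

Let $Z$ be the L\'evy process with $Z_0=0$ and generator
\[
\cL v:=\lim_{\delta\to0}\cL_\delta v,\qquad \cL_\delta v(x):=\int_{|y|>\delta}[v(x+y)-v(x)]\,\pi(\rd y).
\]
Let $(\mathcal F_t)$ be its augmented natural filtration. The price of a displacement is $\ell(a):=\max_{p\in K}p\cdot a$. The function $\ell$ is smooth off the origin, $\ell(a)\ge c|a|$, and $D^2\ell(a)$ is positive definite on $a^\perp$. For $p\in K$ and $a\ne0$, the equality $p\cdot a=\ell(a)$ holds if and only if $p\in\partial K$ and $a$ is a positive multiple of $DH(p)$. In that case $D\ell(a)=p$. The convexity of $H$ gives
\begin{equation}\label{Hl}
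\ell(DH(p))\le p\cdot DH(p)-H(p),\qquad p\cdot DH(p)\ge H(p)-H(0).
\end{equation}

Let $\xi$ be an adapted c\`adl\`ag process of locally finite variation with $\xi_{0-}=0$. For $x\in\R^n$ set
\[
X_t=x+Z_t-\xi_t,\qquad \Lambda_t=\int_{[0,t]}\ell\Big(\frac{\rd\xi}{\rd|\xi|}\Big)\rd|\xi| .
\]
We call $\xi$ \emph{admissible} if $\E[\int_0^Th(X_t)\rd t+\Lambda_T]<\infty$ for all $T$. By Picard iteration in $L^1$, the backward equation
\[
Y^T_t=\E\Big[\int_t^T\big(h(X_r)+G(Y^T_r)\big)\rd r+\Lambda_T-\Lambda_t\,\Big|\,\mathcal F_t\Big],\qquad 0\le t\le T,
\]
then has a unique integrable solution. Linearizing $G$ shows that $J_T:=\Lambda_0+Y_0^T$ is nonnegative and nondecreasing in $T$. We put $J(x;\xi):=\lim_{T\to\infty}J_T$. For $G(y)=-\rho y$ this is the usual cost $\E\int_{[0,\infty)}e^{-\rho t}(h(X_t)\rd t+\rd\Lambda_t)$.

\smallskip
\textbf{Problem (SC).} \emph{For $x\in\R^n$, find an admissible control attaining $V(x):=\inf_\xi J(x;\xi)$.}
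\smallskip

The associated HJB equation is
\begin{equation}\label{HJB}
\min\{\cL V+h+G(V),\ -H(DV)\}=0\quad\text{in }\R^n .
\end{equation}
For a noninteger $a>0$, $C^a$ denotes the usual H\"older space.

\begin{theorem}\label{main}
Assume {\rm(C1)--(C4)}, and let $\cO:=\{H(DV)<0\}$ and $\nu:=DH(DV)$.

{\rm(i)} $V$ is convex, belongs to $C^{2+s}_{\rm loc}(\R^n)$, and satisfies \eqref{HJB} at every point.

{\rm(ii)} $\cO$ is nonempty and bounded. Its boundary is a $C^{1,\alpha}$ hypersurface for some $\alpha>0$, and $\nu$ points strictly outwards there. The least eigenvalue of $D^2V$ satisfies
\[
c\operatorname{dist}(x,\partial\cO)^s\le\lambda_{\min}(D^2V(x))\le C\operatorname{dist}(x,\partial\cO)^s,\qquad x\in\cO .
\]
In particular, for $\gamma>s$, $V$ is not $C^{2+\gamma}$ near any point of $\partial\cO$.

{\rm(iii)} For every $x$ there is exactly one optimal control. It is the unique adapted solution of the Skorokhod problem
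\begin{equation}\label{Sk}
X_t=x+Z_t-\xi_t\in\overline\cO,\qquad \xi_t=\int_{[0,t]}\nu(X_r)\,\rd\eta_r,\qquad \int_{[0,\infty)}1_{\cO}(X_r)\,\rd\eta_r=0,
\end{equation}
where $\eta$ is c\`adl\`ag and nondecreasing, with $\eta_{0-}=0$.
\end{theorem}

The proof is completed in Section 5. We shall use the following known facts; \cite{FR} is a general reference. Let $S$ be the stable process with generator $L$, and put $\tau_B:=\inf\{t\ge0:S_t\notin B\}$. Let $\mathcal Iv=c|\cdot|^{2s-n}*v$ be the Riesz potential, so that $L\mathcal Iv=-v$.

\smallskip
\textbf{(F1)} (Schauder estimates \cite{Si,FR}.) Let $a>0$ and $a+2s$ be nonintegers. Then $L$ maps $C^{a+2s}(\R^n)$ into $C^a(\R^n)$. If $v$ is bounded and $Lv\in C^a(B)$ for a ball $B$, then $v\in C^{a+2s}_{\rm loc}(B)$. If $v$ is bounded and $Lv\in C^a(\R^n)$, then $v\in C^{a+2s}(\R^n)$.

\textbf{(F2)} For $|x|<r$, $\E_x\tau_{B_r}=c(r^2-|x|^2)^s$. The exit position $S_{\tau_{B_r}}$ has the density $c'(r^2-|x|^2)^s(|y|^2-r^2)^{-s}|x-y|^{-n}$ on $\{|y|>r\}$.

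\textbf{(F3)} (Silvestre \cite{Si}.) Let $\psi_0\in C^{1+s}(\R^n)$ have compact support. Suppose that $U\ge\psi_0$ is continuous and vanishes at infinity, that $LU\le0$ in $\R^n$, and that $LU=0$ in $\{U>\psi_0\}$. Then $U\in C^{1+\beta}$ for all $\beta\in(0,s)$.

\textbf{(F4)} (Boundary Harnack principle \cite{RS2}.) Let $\Omega\cap B_1$ be the part of $B_1$ below a Lipschitz graph through $0$. There are $\delta_0,\alpha>0$, depending only on $n$, $s$ and the Lipschitz constant, with the following property. Suppose that $v_1,v_2\ge0$ are continuous on $\R^n$, vanish on $B_1\setminus\Omega$, and satisfy $|Lv_i|\le\delta_0$ in $\Omega\cap B_1$ and $\int v_i(1+|x|^{n+2s})^{-1}\rd x=1$. Then $v_1/v_2\in C^\alpha(\overline\Omega\cap B_{1/2})$.

\textbf{(F5)} (\cite{RS1,FR}.) Let $\Omega$ be a bounded open set with $C^{1,\alpha}$ boundary. If $v$ is continuous, vanishes outside $\Omega$, and $Lv\in L^\infty(\Omega)$, then $v\in C^s(\R^n)$. Moreover, $\E_x\tau_\Omega\ge c\operatorname{dist}(x,\partial\Omega)^s$ in $\Omega$.
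\smallskip

Throughout, $c$ and $C$ are positive constants that may change from line to line. They may depend on the data, on the exponents under discussion, and on a fixed bounded region.

\section{HJB equation and second order estimates}

\subsection{The three-point estimate}

\begin{proposition}\label{exist}
There is a convex function $u\ge0$ with $Du\in K$ and $0\le D^2u\le CI$ a.e.\ in $\R^n$, such that
\[
f:=\cL u+h+G(u)
\]
is continuous and nonnegative, vanishes on $\{H(Du)<0\}$, and is at least $1$ outside some ball $B_{R_0}$.
\end{proposition}

\begin{proof}
\emph{Step 1.} For $\delta\in(0,1)$ let $n_\delta=\pi(\{|y|>\delta\})$, and define
\[
\cP v=\frac{h+G(v)+\lambda v+\int_{|y|>\delta}v(\cdot+y)\pi(\rd y)}{\lambda+n_\delta},\qquad \cM v(x)=\min_z\{v(z)+\ell(x-z)\}.
\]
Consider the convex functions $v\ge0$ such that $v(x)-v(x')\le\ell(x-x')$ and $v-\ell$ is bounded. They form a complete space for the uniform distance. The function $y\mapsto G(y)+\lambda y$ is convex, with derivative in $[0,\lambda-\rho]$. Hence $\cP v$ is convex, nonnegative and superlinear, and $\cM\cP$ maps the space into itself. It is a contraction with constant $1-\rho/(\lambda+n_\delta)$.

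Let $u_\delta$ be the fixed point. Then
\[
f_\delta:=(\lambda+n_\delta)(\cP u_\delta-u_\delta)=\cL_\delta u_\delta+h+G(u_\delta)\ge0 .
\]
If $z$ attains the minimum in $\cM\cP u_\delta(x)$, then $u_\delta(x)\le u_\delta(z)+\ell(x-z)\le\cP u_\delta(z)+\ell(x-z)=u_\delta(x)$. Thus
\begin{equation}\label{minz}
f_\delta(z)=0,\qquad u_\delta(x)-u_\delta(z)=\ell(x-z).
\end{equation}

\emph{Step 2.} Write $\Delta^2_ev(x)=v(x+e)+v(x-e)-2v(x)$. By (C1), uniformly in $\delta$,
\begin{equation}\label{split}
\cL_\delta v=\frac12\int_{\delta<|y|\le1}\Delta^2_yv\,\pi_s(\rd y)+O(\operatorname{Lip}v).
\end{equation}
Let $M=2\max_K|p|$. The function $u_\delta-M\sqrt{1+|x|^2}$ attains its maximum in $\overline B_2$. At that point \eqref{split} gives $\cL_\delta u_\delta\le C$, so $\rho u_\delta\le-G(u_\delta)\le C$ there. Therefore $u_\delta\le C(1+|x|)$.

By convexity and \eqref{split}, $\cL_\delta u_\delta\ge-C$ everywhere. Hence $f_\delta\ge h-C(1+|x|)\ge1$ outside a ball $B_{R_0}$ independent of $\delta$.

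\emph{Step 3.} Fix $|e|\le1$, and put $\Theta=\sup\Delta_e^2u_\delta<\infty$. Given $x$, choose $z\in B_{R_0}$ as in \eqref{minz}. Apply the same displacement to the three points $x$ and $x\pm e$. This gives $\Delta^2_eu_\delta(x)\le\Delta_e^2\cP u_\delta(z)$. The first differences of $u_\delta$ are $O(|e|)$, so Taylor's formula yields
\[
\Delta_e^2\big(G(u_\delta)+\lambda u_\delta\big)\le(\lambda-\rho)\Theta+C|e|^2 .
\]
Also $\Delta_e^2h(z)\le C|e|^2$. Hence $(\lambda+n_\delta)\Theta\le(\lambda-\rho+n_\delta)\Theta+C|e|^2$, that is, $\Theta\le C|e|^2/\rho$.

\emph{Step 4.} Along a subsequence, $u_\delta\to u$ in $C^1_{\rm loc}$. By dominated convergence, $f_\delta\to f$ pointwise and $f$ is continuous. Suppose that $H(Du(x))<0$. Then $H(Du_\delta(x))<0$ for small $\delta$ in the subsequence. Convexity and \eqref{minz} give $Du_\delta(x)\cdot(x-z)\ge\ell(x-z)$, which forces $z=x$. Thus $f_\delta(x)=0$, and $f(x)=0$.
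\end{proof}

\begin{remark}
Step 3 is the counterpart of the semi-convexity argument in \cite[Section 3]{LLW}. Squared first differences feed the second difference, and dissipativity absorbs them. The jump intensity $n_\delta$ cancels, so the estimate survives the passage to infinite activity.
\end{remark}

\subsection{Rays and a quantitative lower bound}

Until $u=V$ has been proved, we use the notation
\[
p=Du,\quad w=-H(p),\quad \nu=DH(p),\quad \cO=\{w>0\},\quad d(x)=\operatorname{dist}(x,\partial\cO).
\]
Thus $\cO\subset B_{R_0}$ and $f=0$ on $\overline\cO$. Let $\Phi_t$ be the flow of the bounded Lipschitz field $\nu$. By \eqref{Hl},
\begin{equation}\label{speed}
\nu\cdot Du\ge c\quad\text{and}\quad|\nu|\ge c\qquad\text{on }\{w\le|H(0)|/2\}.
\end{equation}

\begin{lemma}\label{rays}
Let $x\notin\cO$. For $t\ge0$,
\[
\Phi_tx=x+t\nu(x),\qquad p(\Phi_tx)=p(x),\qquad u(\Phi_tx)=u(x)+t\ell(\nu(x)).
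\]
In particular, $\cO^c$ is forward invariant and $\cO$ is backward invariant. Moreover,
\[
\sigma(x):=\inf\{t\ge0:\Phi_{-t}x\in\cO\}\le C(1+|x|),\qquad \Pi x:=\Phi_{-\sigma(x)}x=x-\sigma(x)\nu(x)\in\partial\cO .
\]
\end{lemma}

\begin{proof}
The function $t\mapsto\nu(x)\cdot p(x+t\nu(x))$ is nondecreasing. It starts at $\ell(\nu(x))$, which is its largest possible value. Since $p(x)$ is the only maximizer of $\nu(x)\cdot q$ over $q\in K$, the gradient is constant on the ray. This proves the first assertions. By \eqref{speed}, $u\ge0$ decreases at rate at least $c$ along the backward flow outside $\cO$. This bounds $\sigma$, and shows that $\cO\ne\emptyset$. Finally, apply the first assertion at $\Pi x$.
\end{proof}

Let $\varphi(x)=\E_x\tau_\cO$. This function is bounded and vanishes outside $\cO$. Choose smooth open sets $\cO_j\Subset\cO$ increasing to $\cO$, and put $\varphi_j(x)=\E_x\tau_{\cO_j}$. Then $\varphi_j$ is continuous on $\R^n$, is smooth in $\cO_j$, and satisfies $L\varphi_j=-1$ there. By quasi-left continuity, $\tau_{\cO_j}\uparrow\tau_\cO$ and $S_{\tau_{\cO_j}}\to S_{\tau_\cO}$ a.s. In particular $\varphi_j\uparrow\varphi$. Define
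\[
N_R(x)=1+\int_{|y|>R}\frac{\varphi(x+y)}{|y|^{n+2s}}\rd y,\qquad N(x)=N_0(x)\in[1,\infty].
\]

\begin{lemma}\label{exit}
For all $x\in\R^n$ and $R>0$ we have $\varphi\le CR^{2s}N_R(x)$ on $\overline B_R(x)$. If $B_R(x)\subset\cO$, then $\varphi(x)\ge cR^{2s}N_R(x)$.
\end{lemma}

\begin{proof}
For a ball $B$, the strong Markov property gives $\varphi(x')\le\E_{x'}\tau_B+\E_{x'}\varphi(S_{\tau_B})$, with equality if $B\subset\cO$. Taking $B=B_R(x)$ and $x'=x$, we obtain the lower bound from (F2). For the upper bound, take $B=B_r(x)$ and average over $r\in[2R,3R]$. For $|x'-x|\le R$, the averaged exit density at $x+y$ is at most $CR^{2s}|y|^{-n-2s}1_{\{|y|>2R\}}$.
\end{proof}

\begin{proposition}\label{lower}
{\rm(i)} $D^2u\ge c\varphi I$ a.e.

{\rm(ii)} Let $z\in\partial\cO$ and $F(t)=f(z+t\nu(z))$. On every bounded interval $(0,t_1)$,
\begin{equation}\label{Fpp}
F''\ge cN(z+t\nu(z))\,\rd t
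\end{equation}
as measures. Consequently $F$ is convex and strictly increasing, and $\{f=0\}=\overline\cO$.
\end{proposition}

\begin{proof}
(i) Let $|e|=1$, and let $v\ge0$ be a mollification of $u_{ee}$ at a scale smaller than $\operatorname{dist}(\cO_j,\cO^c)$. Differentiating $f=0$ twice and using (C3) and (C4), we get $\cL v\le-c_0+\lambda v$ in $\cO_j$. Since $m$ is finite, $\cL\varphi_j\ge-C$ there. The constants do not depend on $j$.

If $a\varphi_j-v$ has a positive maximum for some $a>0$, this maximum lies in $\cO_j$. At that point
\[
0\ge\cL(a\varphi_j-v)\ge-Ca+c_0-\lambda a\sup\varphi .
\]
This is impossible for a small fixed $a$. Thus $v\ge a\varphi_j$, and (i) follows on passing to the limit. Since $\varphi_j$ is continuous, the same passage shows that the bound holds on every line.

(ii) Write $x_t=z+t\nu(z)$. The function $u(x_t)$ is affine, so $G(u(x_t))$ is convex. Also $h(x_t)''\ge c$. By the last observation in (i), $[u(x_t+y)-u(x_t)]''\ge c\varphi(x_t+y)$ for every $y$. Integrating over $|y|>\delta$ and letting $\delta\to0$, we obtain
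\[
F''\ge c+c\int\varphi(x_t+y)\pi(\rd y).
\]
The integral is nonnegative, and is at least $c_{n,s}N(x_t)-C$. This proves \eqref{Fpp}. The remaining claims follow from $F\ge0=F(0)$ and Lemma \ref{rays}.
\end{proof}

\section{Smooth fit and regularity of the free boundary}

\begin{theorem}\label{reg}
Assertions {\rm(i)} and {\rm(ii)} of Theorem \ref{main} hold with $u$ in place of $V$.
\end{theorem}

We prove this by an iteration, which needs five lemmas. Put $\delta_yp(x)=p(x+y)-p(x)$. We say that $(P_\gamma)$ holds if, for $x$ in bounded sets and $0<|y|,|x-x'|\le1$,
\[
|\delta_yp(x)-\delta_yp(x')|\le C\min\{|y|\,|x-x'|^\gamma,\ |x-x'|\,|y|^\gamma\}.
\]
This property becomes stronger as $\gamma$ increases. It holds for $\gamma\le0$, because $p$ is Lipschitz. It holds for $\gamma\in(0,1)$ if $u\in C^{2+\gamma}_{\rm loc}$.

We call $\gamma\in(s-1,1)\setminus\{0,2s-1\}$ \emph{available} if $(P_\gamma)$ holds. For such $\gamma$ we set
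\begin{equation}\label{exps}
\kappa=\min\{1,\,2+\gamma-2s\}>1-s,\qquad \theta=\min\Big\{1,\frac{1+\gamma}{2s}\Big\}>\frac12 .
\end{equation}
Available exponents exist, since we may take $\gamma<0$.

\subsection{An obstacle problem for the gradient constraint}

\begin{lemma}\label{obst}
The distribution $k:=\nu\cdot Df=\dv(f\nu)-f\dv\nu$ is nonnegative and vanishes in $\cO$. There is a function $g$ such that
\begin{equation}\label{Lw}
Lw=g-k\quad\text{in }\R^n .
\end{equation}
If $\gamma$ is available, then $|g(x)-g(x')|\le C|x-x'|^\kappa$ on bounded sets.
\end{lemma}

\begin{proof}
We have $f(x+t\nu(x))\ge f(x)$ for all $x$ and $t>0$. In $\cO$ this holds because $f(x)=0$, and outside $\cO$ it follows from Proposition \ref{lower}. Let $\zeta\ge0$ be a test function. For small $t$, a bi-Lipschitz change of variables gives
\[
0\le\frac1t\int\zeta(x)[f(x+t\nu(x))-f(x)]\rd x=\int f\zeta_t\,\rd x .
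\]
The functions $\zeta_t$ are uniformly bounded, have a common compact support, and converge to $-\dv(\zeta\nu)$ in distributions. They therefore converge weakly-$*$ in $L^\infty$, and $k\ge0$. Clearly $k=0$ in $\cO$.

Let the subscript $\eps$ denote mollification. Differentiating the definition of $f$ gives
\[
Lp_\eps=Df_\eps+q_\eps,\qquad q:=-Dh-G'(u)p-\int\delta_yp\,m(\rd y),
\]
where $q$ is locally Lipschitz. Set
\[
\Gamma(x)=\int\big[H(p(x+y))-H(p(x))-DH(p(x))\cdot\delta_yp(x)\big]\pi_s(\rd y),
\]
and define $\Gamma^\eps$ in the same way from $p_\eps$. Then $L[H(p_\eps)]=DH(p_\eps)\cdot(Df_\eps+q_\eps)+\Gamma^\eps$. We let $\eps\to0$, writing the term with $Df_\eps$ in divergence form. This gives \eqref{Lw} with $g=-\nu\cdot q-\Gamma$.

The integrand of $\Gamma$ equals $B(x,y)[\delta_yp(x),\delta_yp(x)]$. Here $B=\int_0^1(1-t)D^2H(p(x)+t\delta_yp(x))\rd t$ is bounded and Lipschitz in $x$, uniformly in $y$. For $r=|x-x'|\le1$, property $(P_\gamma)$ therefore gives
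\[
|\Gamma(x)-\Gamma(x')|\le Cr+Cr^\gamma\int_{|y|<r}|y|^2\pi_s(\rd y)+Cr\int_{r<|y|<1}|y|^{1+\gamma}\pi_s(\rd y)\le Cr^\kappa .\qedhere
\]
\end{proof}

\begin{lemma}\label{grad}
Let $(2s-1)^+<\beta<s$. Then $w\in C^{1+\beta}(\R^n)$, $k$ is continuous, and on bounded sets
\begin{equation}\label{wk}
w\le Cd^{1+\beta},\qquad k\le Cd^{1+\beta-2s}.
\end{equation}
Moreover, $\frac{\rd}{\rd t}f(\Phi_tx)=k(\Phi_tx)$ for all $x$ and $t$. If $\gamma$ is available, then everywhere
\begin{equation}\label{key}
\nu\cdot Dw\le-c|\nu|^2\varphi,\qquad |Dw|\le C\varphi^\theta .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1.} Choose $\chi,\chi_1\in C_c^\infty(\R^n;[0,1])$ with $\chi=1$ near $\overline\cO$ and $\chi_1=1$ on $\operatorname{supp}\chi$. Put
\[
\tilde g=\chi g+(1-\chi)Lw,\qquad \psi=\mathcal I\tilde g,\qquad U=w+\psi .
\]
Outside $\overline\cO$ the function $Lw$ is smooth, and it decays like $|x|^{-n-2s}$. Thus $\tilde g$ is globally $\kappa$-H\"older, and $\psi$ vanishes at infinity. By (F1) and \eqref{exps}, $\psi\in C^{1+s}(\R^n)$.

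By \eqref{Lw}, $LU=-\chi k\le0$, so $U\ge0$ by the maximum principle. It follows that $U\ge\chi_1\psi$, and that $LU=0$ on $\{U>\chi_1\psi\}\subset\cO\cup(\operatorname{supp}\chi)^c$. Now (F3) gives $w\in C^{1+\beta}$. By (F1), $k=g-Lw\in C^{1+\beta-2s}_{\rm loc}$. Since $w$ and $Dw$ vanish outside $\cO$ and $k$ vanishes in $\cO$, we get \eqref{wk}.

If $\vartheta_\eps$ is the mollifier, then
\[
(\nu\cdot Df_\eps-k_\eps)(x)=\int[f(y)-f(x)]\big[(\nu(x)-\nu(y))\cdot D\vartheta_\eps(x-y)+\dv\nu(y)\,\vartheta_\eps(x-y)\big]\rd y .
\]
This tends to zero locally uniformly, because $f$ is continuous and $\nu$ is Lipschitz. Integrating along the flow proves the formula for $f(\Phi_tx)$.

\emph{Step 2.} We have $\nu\cdot Dw=-D^2u[\nu,\nu]$ a.e. The first inequality in \eqref{key} thus follows from Proposition \ref{lower} and the continuity of $Dw$ and of the $\varphi_j$.

The function $DU$ is bounded and uniformly continuous, and $LDU=0$ in $\cO$. Apply Dynkin's formula to its mollifications in $\cO_j$ and pass to the limit. We get $DU(x)=\E_xDU(S_{\tau_\cO})$. Since $Dw=0$ outside $\cO$,
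\[
Dw(x)=\E_xD\psi(S_{\tau_\cO})-D\psi(x),\qquad x\in\cO .
\]
Put $v=D\psi$, and use an even mollifier. Dynkin's formula for $v_\eps$ gives
\begin{equation}\label{interp}
|Dw(x)|\le2\|v-v_\eps\|_\infty+\|Lv_\eps\|_\infty\,\varphi(x).
\end{equation}
If $\gamma>2s-1$, then $Lv=-D\tilde g$ is bounded, and we let $\eps\to0$.

If $\gamma<2s-1$, then $v\in C^{1+\gamma}(\R^n)$ by (F1). Hence $\|v-v_\eps\|_\infty\le C\eps^{1+\gamma}$ and $|\Delta_y^2v_\eps|\le C\min\{\eps^{\gamma-1}|y|^2,|y|^{1+\gamma}\}$. The latter gives $\|Lv_\eps\|_\infty\le C\eps^{1+\gamma-2s}$. We take $\eps=\varphi(x)^{1/(2s)}$ in \eqref{interp}.
\end{proof}

\subsection{Estimates on the two sides of the free boundary}

Inside $\cO$ we estimate
\[
Q(x):=\int_0^\infty w(\Phi_tx)\,\rd t .
\]
Note that $Q=0$ outside $\cO$.

\begin{lemma}\label{inside}
If $\gamma$ is available, then $Q\le Cd^{1/\theta}w^{2-1/\theta}$ at all points of $\cO$ close enough to $\partial\cO$.
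\end{lemma}

\begin{proof}
Let $x'\in\cO$ and $R=d(x')$. The two parts of Lemma \ref{exit} give $\varphi\le C\varphi(x')$ on $B_R(x')$. Integrating the second inequality in \eqref{key} from a nearest boundary point, we obtain
\begin{equation}\label{wphi}
w(x')\le Cd(x')\varphi(x')^\theta .
\end{equation}

Now let $x\in\cO$ satisfy $w(x)\le|H(0)|/2$. Put $r=d(x)$ and $\omega(t)=w(\Phi_tx)$. The function $\omega$ is nonincreasing. By \eqref{speed}, the trajectory leaves the bounded set $\cO$ within a bounded time. Since $\cO^c$ is forward invariant, $d(\Phi_tx)\le Cr$ until then. By \eqref{key} and \eqref{wphi},
\[
-\omega'\ge c\varphi(\Phi_tx)\ge c(\omega/r)^{1/\theta}.
\]
As $\theta>1/2$, it follows that
\[
Q(x)\le Cr^{1/\theta}\int_{\{\omega>0\}}\omega^{1-1/\theta}(-\omega')\,\rd t\le Cr^{1/\theta}w(x)^{2-1/\theta}.\qedhere
\]
\end{proof}

\begin{lemma}\label{outside}
If $\gamma<2s-1$ is available, then $f\le Cd^{\kappa/\theta}k^{2-1/\theta}$ at all points outside $\cO$ close enough to $\partial\cO$.
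\end{lemma}

\begin{proof}
\emph{Step 1.} We claim that
\begin{equation}\label{kN}
k(x)\le Cr^\kappa N(x)^\theta\qquad\text{whenever }x\notin\cO\text{ and }d(x)<r\le1 .
\end{equation}
We may assume that $M:=N(x)^\theta$ is finite. By Lemma \ref{exit}, \eqref{key} and $2s\theta=1+\gamma$,
\begin{equation}\label{growth}
|Dw(x+y)|\le CM|y|^{1+\gamma},\qquad y\in\R^n .
\end{equation}
Since $w(x)=0$, this gives $b:=\max_{\overline B_{8r}(x)}w\le CMr^{2+\gamma}$.

Choose $x_0\in\cO\cap B_r(x)$. Fix a smooth $\zeta:\R^n\to[0,1]$ with $\zeta(0)=0$ and $\zeta=1$ outside $B_1$. The maximum of $w-b\zeta((\cdot-x_0)/r)$ over $\overline B_{8r}(x)$ is at least $w(x_0)>0$. It is therefore attained at a point $x'\in\cO\cap B_{2r}(x)$. Hence
\[
\frac12\int_{|y|<4r}\Delta_y^2w(x')\,\pi_s(\rd y)\le Cbr^{-2s}\le CMr^\kappa .
\]
The corresponding integral at $x$ is nonnegative, because $w\ge0=w(x)$. For the larger jumps, \eqref{growth} and $w(x')\ge0$ give
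\[
\int_{|y|>4r}[w(x'+y)-w(x')-w(x+y)]\,\pi_s(\rd y)\le CMr\int_{|y|>4r}|y|^{1+\gamma}\pi_s(\rd y)\le CMr^\kappa .
\]
Thus $Lw(x')-Lw(x)\le CMr^\kappa$. Since $k(x')=0$, equation \eqref{Lw} yields
\[
k(x)=g(x)-g(x')+Lw(x')-Lw(x)\le CMr^\kappa .
\]

\emph{Step 2.} Let $x\notin\overline\cO$, with $r=d(x)$ small. For $0\le t\le\sigma=\sigma(x)$ put $x_t=\Pi x+t\nu(x)=\Phi_{t-\sigma}x$ and $F(t)=f(x_t)$. Since $\sigma$ is bounded and $\cO$ is backward invariant, $d(x_t)<Cr$.

The derivative $F'(t)=k(x_t)$ is continuous and increasing, and $F'(0)=0$. By \eqref{Fpp} and \eqref{kN},
\[
\rd F'\ge c\,(F'/r^\kappa)^{1/\theta}\,\rd t .
\]
Consequently
\[
f(x)=\int_0^\sigma F'\,\rd t\le Cr^{\kappa/\theta}\int_0^\sigma(F')^{1-1/\theta}\,\rd F'\le Cr^{\kappa/\theta}k(x)^{2-1/\theta}.\qedhere
\]
\end{proof}

The next lemma turns the decay of $f$ and $Q$ into regularity of $u$. It assumes nothing about the shape of $\partial\cO$.

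\begin{lemma}\label{prop}
Let $0<\mu\le s$. If $f\le Cd^{2+\mu-2s}$ and $Q\le Cd^{2+\mu}$ near $\partial\cO$, then $u\in C^{2+\mu}_{\rm loc}(\R^n)$.
\end{lemma}

\begin{proof}
By Campanato's characterization of H\"older spaces, it suffices to approximate $u(x+e)$ by a quadratic polynomial in $e$ with error $O(|e|^{2+\mu})$, uniformly for $x$ in bounded sets.

\emph{Step 1: points of $\overline\cO$.} Let $B=B_{R_0+2}$, and choose $\chi_2\in C_c^\infty$ equal to $1$ on $B_{R_0+3}$. In $B$ we have
\[
L(\chi_2u)-f=-h-G(u)-\cL((1-\chi_2)u)-\int[(\chi_2u)(\cdot+y)-\chi_2u]\,m(\rd y).
\]
The right side is $C^{1,1}$ in $B$, by (C1) and Proposition \ref{exist}. Put $P=\mathcal I(f1_B)$. By (F1), $u+P\in C^{2+s}(B_{R_0+1})$.

For $z\in\overline\cO$ we have $f(y)\le C|y-z|^{2+\mu-2s}$ on $B$. In the integral defining $P(z+e)$, subtract from the kernel $|z+e-y|^{2s-n}$ its Taylor polynomial of degree two in $e$. Over $\{|y-z|<2|e|\}$, the kernel and each of the three Taylor terms contribute $O(|e|^{2+\mu})$. Over the complement, the remainder contributes at most
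\[
C|e|^3\int_{|y-z|>2|e|}|y-z|^{\mu-1-n}\rd y\le C|e|^{2+\mu}.
\]
Hence there are bounded symmetric matrices $A(z)$ such that, uniformly in $z\in\overline\cO$,
\begin{equation}\label{Taylor}
u(z+e)=u(z)+p(z)\cdot e+\tfrac12A(z)[e,e]+O(|e|^{2+\mu}).
\end{equation}

\emph{Step 2: points outside $\overline\cO$.} Write $x=z+\sigma\nu_0$, where $z=\Pi x$, $\sigma=\sigma(x)>0$ and $\nu_0=\nu(z)$. For small $e$ define
\[
E(a)=u(z+e-\sigma a)+\sigma\ell(\nu_0+a),\qquad a\in\R^n .
\]
Since $Du\in K$, we have $u(x+e)\le E(a)$ for every $a$.

For the reverse bound let $x'=\Phi_{-\sigma}(x+e)$. Then $|\Phi_tx'-\Phi_tz|\le C|e|$ for $0\le t\le\sigma$. Hence $x+e-x'=\sigma(\nu_0+a_e)$ with $|a_e|\le C|e|$, and $d(x')\le C|e|$. By \eqref{Hl} and the sublinearity of $\ell$,
\[
u(x+e)-u(x')=\int_0^\sigma(p\cdot\nu)(\Phi_tx')\rd t\ge\int_0^\sigma(\ell(\nu)-w)(\Phi_tx')\rd t\ge\sigma\ell(\nu_0+a_e)-Q(x').
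\]
Thus $u(x+e)\ge E(a_e)-C|e|^{2+\mu}$.

For $|a|\le C|e|$, expansion \eqref{Taylor} and $D\ell(\nu_0)=p(z)$ give
\begin{gather*}
E(a)=u(x)+p(z)\cdot e+\tfrac12\mathfrak q(e,a)+O(|e|^{2+\mu}),\\
\mathfrak q(e,a):=A(z)[e-\sigma a,e-\sigma a]+\sigma D^2\ell(\nu_0)[a,a].
\end{gather*}
Since $u$ is convex and is affine on the ray, $A(z)\ge0$ and $A(z)\nu_0=0$. Also $D^2\ell(\nu_0)\nu_0=0$. So $\mathfrak q(e,\cdot)$ is minimized by the solution $a^*\in\nu_0^\perp$ of
\[
(D^2\ell(\nu_0)+\sigma A(z))a^*=A(z)e .
\]
This solution is linear in $e$, and $|a^*|\le C|e|$ uniformly in $\sigma$. Using $a^*$ in the upper bound and $a_e$ in the lower bound, we conclude that
\[
u(x+e)=u(x)+p(z)\cdot e+\tfrac12\mathfrak q(e,a^*)+O(|e|^{2+\mu}).\qedhere
\]
\end{proof}

\subsection{The iteration and the optimal exponent}

\begin{proof}[Proof of Theorem \ref{reg}]
\emph{Step 1: some $\gamma>2s-1$ is available.} Let $\gamma<2s-1$ be available, and let $\beta$ be as in Lemma \ref{grad}. Put $\mu=\beta(2-1/\theta)\in(0,s)$. Since $\kappa=1-2s+2s\theta$,
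\[
\frac1\theta+(1+\beta)\Big(2-\frac1\theta\Big)=2+\mu,\qquad \frac\kappa\theta+(1+\beta-2s)\Big(2-\frac1\theta\Big)=2+\mu-2s .
\]
By \eqref{wk} and Lemmas \ref{inside} and \ref{outside}, the hypotheses of Lemma \ref{prop} are satisfied. Hence $(P_\mu)$ holds. Letting $\beta\uparrow s$, we obtain $(P_\mu)$ for every
\[
\mu<\Psi(\gamma):=2s\Big(1-\frac s{1+\gamma}\Big).
\]

Let $\gamma^*=\sup\{\gamma<1:(P_\gamma)\text{ holds}\}\ge0$, and suppose that $\gamma^*\le2s-1$. Letting $\gamma\uparrow\gamma^*$ through available exponents, we get $\gamma^*\ge\Psi(\gamma^*)$. But $\Psi(\gamma)-\gamma$ is concave. It equals $2s(1-s)>0$ at $\gamma=0$, and $1-s>0$ at $\gamma=2s-1$. This is a contradiction.

From now on we may take $\kappa=\theta=1$. In particular, $g$ is locally Lipschitz and $|Dw|\le C\varphi$.

\emph{Step 2: the boundary is Lipschitz.} By \eqref{speed}, \eqref{key} and the continuity of $\nu$, there is $\delta>0$ such that, for all $z\in\partial\cO$,
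\begin{equation}\label{cone}
e\cdot Dw\le-c\varphi\quad\text{in }B_\delta(z)\qquad\text{whenever }|e-\nu(z)|<\delta .
\end{equation}
Thus $w$ is nonincreasing near $z$ in an open cone of directions around $\nu(z)$. Consequently $\cO=\{w>0\}$ is, near $z$, the region below a Lipschitz graph over $\nu(z)^\perp$. Moreover, $z-te\in\cO$ for these $e$ and small $t>0$.

Let $x\notin\overline\cO$ be close to $\partial\cO$, and let $z$ be a nearest boundary point. For $t=Cd(x)$ with $C$ large,
\[
x-t\nu(x)=z-t\big(\nu(x)-(x-z)/t\big)\in\cO .
\]
Therefore
\begin{equation}\label{sig}
\sigma(x)\le Cd(x).
\end{equation}

\emph{Step 3: the boundary is $C^{1,\alpha}$.} Since $\cO$ is Lipschitz, $\varphi$ is continuous on $\R^n$. In $\cO$ we have $L\varphi=-1$ and $L\partial_iw=\partial_ig\in L^\infty$. Choose $M$ with $M\varphi+\partial_iw\ge\varphi$. For $z\in\partial\cO$ and small $r>0$ put
\[
v_1=(M\varphi+\partial_iw)(z+r\,\cdot),\qquad v_2=\varphi(z+r\,\cdot).
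\]
For $j=1,2$ we have $|Lv_j|\le Cr^{2s}$ in the rescaled domain, while
\[
\int\frac{v_j(x)}{1+|x|^{n+2s}}\rd x\ge cr^{2s}(N_r(z)-1).
\]
By Lemma \ref{exit}, $\varphi\ge cd^{2s}$ in $\cO$. The interior cone at $z$ then shows that $N_r(z)\to\infty$ as $r\to0$. So for small $r$, (F4) applies to the normalized functions.

By compactness, $Dw/\varphi$ is $C^\alpha$ up to the boundary, in a neighbourhood of $\partial\cO$, for some $\alpha>0$. By \eqref{cone}, its component along $\nu(z)$ is at most $-c$ near $z$. Hence the level sets $\{w=\eps\}$ are graphs near $z$, with $C^{1,\alpha}$ norms bounded independently of $\eps$. Letting $\eps\to0$, we find that $\partial\cO$ is $C^{1,\alpha}$. By \eqref{cone}, $\nu$ points strictly outwards.

\emph{Step 4: the optimal exponent.} Applying (F5) to $\partial_iw$ gives $w\in C^{1+s}(\R^n)$. By (F1), $k\in C^{1-s}_{\rm loc}$. Thus $w\le Cd^{1+s}$ and $k\le Cd^{1-s}$. Lemma \ref{inside} with $\theta=1$ yields $Q\le Cd^{2+s}$ near $\partial\cO$. The convexity of $f$ on rays and \eqref{sig} give $f\le\sigma k\le Cd^{2-s}$ at nearby points outside $\cO$. By Lemma \ref{prop}, $u\in C^{2+s}_{\rm loc}(\R^n)$. Equation \eqref{HJB} holds by Proposition \ref{exist}.

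Proposition \ref{lower} and (F5) give $D^2u\ge cd^sI$ in $\cO$. On $\partial\cO$ we have $D^2u\,\nu=-Dw=0$, so the least eigenvalue vanishes there. The upper bound $Cd^s$ now follows from $D^2u\in C^s_{\rm loc}$.
\end{proof}

\section{Stochastic verification theorem and the optimal control}

Let $\xi$ be adapted, c\`adl\`ag and of locally finite variation, with continuous part $\xi^c$. Define
\[
D_t=\int_0^tf(X_r)\rd r+\int_0^t\big[\ell(\rd\xi^c_r)-Du(X_r)\cdot\rd\xi^c_r\big]+\sum_{0\le r\le t}\big[\ell(\Delta\xi_r)+u(X_r)-u(X_r+\Delta\xi_r)\big].
\]
Each of the three terms is nonnegative and nondecreasing. Since $u\in C^2$, It\^o's formula gives
\begin{equation}\label{Ito}
u(X_t)+\int_0^t\big(h+G(u)\big)(X_r)\,\rd r+\Lambda_t=u(x)+D_t+M_t .
\end{equation}
Here $M$ is the compensated Poisson integral of $u(X_{r-}+y)-u(X_{r-})$. It is a martingale, because $u$ is Lipschitz and (C1) holds.

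\begin{lemma}\label{zero}
$D\equiv0$ if and only if $\xi$ solves \eqref{Sk}, with $\cO$ and $\nu$ defined from $u$. In that case $\xi$ is admissible.
\end{lemma}

\begin{proof}
By Proposition \ref{lower} and right continuity, the first term of $D$ vanishes if and only if $X$ stays in $\overline\cO$. The second vanishes if and only if, $|\rd\xi^c|$-a.e., $Du(X)\in\partial K$ and $\rd\xi^c$ has the direction of $\nu(X)$.

A summand with $\Delta\xi_r\ne0$ vanishes if and only if $Du\cdot\Delta\xi_r=\ell(\Delta\xi_r)$ on the segment $[X_r,X_r+\Delta\xi_r]$. By Lemma \ref{rays}, this means that $X_r\notin\cO$ and that $\Delta\xi_r$ is a positive multiple of $\nu(X_r)$. Together these conditions are \eqref{Sk}. When they hold, $X$ is bounded, and \eqref{Ito} gives $\E\Lambda_T<\infty$.
\end{proof}

\begin{theorem}\label{ver}
For every admissible $\xi$ we have $J(x;\xi)\ge u(x)$. Equality holds if and only if $D\equiv0$ a.s.
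\end{theorem}

\begin{proof}
We may assume that $J(x;\xi)<\infty$. By \eqref{Ito}, the process $\bar Y=Y^T-u(X)$ satisfies $J_T-u(x)=D_0+\bar Y_0$ and
\begin{equation}\label{Ybar}
\bar Y_t=\E\Big[-u(X_T)+\int_t^T\big(G(Y^T_r)-G(u(X_r))\big)\rd r+D_T-D_t\,\Big|\,\mathcal F_t\Big].
\end{equation}
Put $a_t=G'(u(X_t))$ and $\cE_t=\exp\int_0^ta_r\rd r\in[e^{-\lambda t},e^{-\rho t}]$. Convexity gives $G(Y^T)\ge G(u(X))+a\bar Y$. Integrating by parts with $\cE$, we obtain
\begin{equation}\label{low}
J_T-u(x)\ge\E\int_{[0,T]}\cE_t\,\rd D_t-\E[\cE_Tu(X_T)].
\end{equation}
The same convexity inequality gives $G(Y^T)\ge aY^T-\lambda u(X)$. Since $h$ is superlinear, it follows that
\[
J_T\ge\E\int_0^T\cE_t\,(h-\lambda u)(X_t)\,\rd t\ge\E\int_0^T\cE_t\,u(X_t)\,\rd t-C .
\]
Hence $\liminf_{T\to\infty}\E[\cE_Tu(X_T)]=0$. By \eqref{low},
\[
J(x;\xi)\ge u(x)+\E\int_{[0,\infty)}e^{-\lambda t}\rd D_t .
\]

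Conversely, suppose that $D\equiv0$, so that $X$ stays in $\overline\cO$. The integrand in \eqref{Ybar} equals $a'_r\bar Y_r$ for an adapted process $a'$ with values in $[-\lambda,-\rho]$. Therefore $|J_T-u(x)|\le e^{-\rho T}\max_{\overline\cO}u$, and $J(x;\xi)=u(x)$.
\end{proof}

It remains to solve the Skorokhod problem. We use the classical argument based on strict convexity; compare \cite{MT}.

\begin{proposition}\label{Skex}
For every $x$ there is exactly one control with $D\equiv0$.
\end{proposition}

\begin{proof}
The function $\hat h=h+G(u)+\lambda u$ is uniformly convex on bounded sets. For an admissible control with uniformly bounded state, \eqref{Ito} gives
\[
\hat J(\xi):=\E\int_{[0,\infty)}e^{-\lambda t}\big(\hat h(X_t)\rd t+\rd\Lambda_t\big)=u(x)+\E\int_{[0,\infty)}e^{-\lambda t}\rd D_t .
\]
Let $\xi,\xi'$ be two such controls, with states in a fixed ball. Since $\hat J((\xi+\xi')/2)\ge u(x)$, convexity yields
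\begin{equation}\label{cauchy}
c\,\E\int_0^\infty e^{-\lambda t}|X_t-X'_t|^2\rd t\le\hat J(\xi)+\hat J(\xi')-2u(x).
\end{equation}
This proves uniqueness.

For existence, let $\xi^j$ be the following control: whenever the state reaches a point $z$ with $\operatorname{dist}(z,\cO)\ge1/j$, move it to $\Pi z$. The intervention times do not accumulate, because $Z$ is c\`adl\`ag. By Lemma \ref{rays}, $D^j_t=\int_0^tf(X^j_r)\rd r$. So $\xi^j$ is admissible by \eqref{Ito}, and $\hat J(\xi^j)\to u(x)$ by the continuity of $f$.

By \eqref{cauchy}, $X^j$ converges in $L^2(e^{-\lambda t}\rd t\otimes\rd\mathbb P)$ to a bounded process $X$. Extend all controls by zero to $t<0$. Along a subsequence, $\xi^j$ converges a.s.\ in $L^1_{\rm loc}(\R)$ to a process $\xi$, which equals $x+Z-X$ for a.e.\ $t\ge0$.

The functional $\int e^{-\lambda t}\ell(\rd\xi)$ is the supremum of $-\int\xi\cdot(e^{-\lambda t}\zeta)'\rd t$ over $\zeta\in C_c^\infty(\R;K)$. It is therefore lower semicontinuous for this convergence. By Fatou's lemma, $\xi$ has a version of locally finite variation. Its right continuous version $\lim_{\eps\downarrow0}\eps^{-1}\int_t^{t+\eps}\xi_r\rd r$ is adapted, and it satisfies $\hat J(\xi)\le u(x)$. Thus it is admissible and $D\equiv0$.
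\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Theorem \ref{ver} and Proposition \ref{Skex} give $V=u$. Assertions (i) and (ii) are then Theorem \ref{reg}. Assertion (iii) follows from Lemma \ref{zero}, Theorem \ref{ver} and Proposition \ref{Skex}.
\end{proof}

\begin{remark}
The optimal control has a simple feedback form. It is idle in $\cO$ and pushes in the direction $-\nu$ on $\partial\cO$. When the noise jumps to a point $z\notin\overline\cO$, the control returns the state at once to $\Pi z$. We have not treated drift terms, anisotropic principal parts, or regularity of $\partial\cO$ beyond $C^{1,\alpha}$.
\end{remark}

\end{document}
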